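\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Ut}{U^{\mathrm{trop}}}

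\title{A Finiteness Theorem for Cluster Varieties of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{cluster varieties; log Calabi--Yau varieties; tropicalization; Donaldson--Thomas transformation; boundedness}
\subjclass[2020]{13F60; 14J32; 14J45}

\begin{document}

\begin{abstract}
Mandel classified rank $2$ cluster varieties using the monodromy of the tropicalization of a general fiber $U$ of the $\X$-space. Those with finite order monodromy form a finite list, indexed by Kodaira's matrices. We prove a finiteness theorem of this kind in every rank, for quivers with a reddening sequence. The monodromy is replaced by the tropical Donaldson--Thomas transformation $\nu$. We define a class of parabolic cluster varieties, which in rank $2$ are those with parabolic monodromy. Outside this class, the varieties $U$ of given rank for which $\nu$ has bounded stretch factor lie in finitely many algebraic families, and the number of non-isolated vertices of the quiver is bounded. In particular, each rank has a finite list of non-parabolic families with periodic Donaldson--Thomas transformation. The proof combines a thick-thin decomposition for self-polar bodies in $\Ut$ with Birkar's boundedness theorems.
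\end{abstract}

\maketitle

\section{Introduction}

The $\X$-space which Fock and Goncharov \cite{FG} attach to a quiver fibers over a torus, and a very general fiber $U$ is a symplectic log Calabi--Yau variety \cite{GHK}. Its dimension $r$ is the rank of the exchange matrix, which may be much smaller than the number $n$ of vertices. As in \cite{Ma}, we call $r$ the \emph{rank}.

For $r=2$, Mandel \cite{Ma} classified these varieties in terms of the monodromy $\mu\in \mathrm{SL}_2(\Z)$ of the tropicalization $\Ut$. Apart from the torus, exactly seven deformation types have monodromy of finite order. They correspond to Kodaira's matrices $II$, $III$, $IV$, $I_0^*$, $IV^*$, $III^*$, $II^*$, and their quivers have at most ten vertices. The arguments rest on the geometry of rational surfaces and on the integral linear structure of $\Ut\setminus\{0\}$, and neither is available when $r>2$.

Here we show that the monodromy controls $U$ in every rank. We assume throughout that the quiver has a \emph{reddening sequence}, i.e., that the negative chamber of its scattering diagram belongs to the cluster complex. There is then a Donaldson--Thomas transformation $\tau$ \cite{GS}. It acts on $\Ut$ by a piecewise linear map $\nu$, which we call the \emph{monodromy}. The exponential growth rate $\lambda\geq 1$ of $\nu$ is its \emph{stretch factor}.

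One class of varieties has to be set aside, since Mandel's surfaces of type $I_k^*$ have $r=2$ and $\lambda=1$, while $n=6+k$. Theta functions give a pairing $u$ on $\Ut$. We call a nonzero rational point $a$ a \emph{cusp} if $u$ vanishes on the $\nu$-orbit of $a$. Cusps are the vertices of a simplicial complex, and $U$ is \emph{parabolic} if this complex is nonempty and contractible (Definition~\ref{cuspdef}). For example, $U$ is not parabolic if $\nu$ fixes no nonzero rational point $a$ with $u(a,a)=0$, or if $\tau^2$ preserves no nontrivial rational fibration of $U$ (Proposition~\ref{criterion}).

\begin{thm}[the non-parabolic cases]\label{main}
Fix $r$ and $\Lambda\geq 1$. Consider all quivers of rank $r$ with a reddening sequence for which $U$ is not parabolic and $\lambda\leq\Lambda$.
\begin{enumerate}
\item The pairs $(U,\tau^2)$ form a bounded family. In particular, the varieties $U$ have only finitely many deformation types.
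\item The number of non-isolated vertices is bounded in terms of $r$ and $\Lambda$.
\item The maps $\nu^2$ fall into finitely many piecewise linear conjugacy classes, and $\lambda$ takes finitely many values.
\item If $\lambda=1$, then $\nu$ has finite order, bounded in terms of $r$.
\end{enumerate}
\end{thm}

A collection is \emph{bounded} if its members are isomorphic to closed fibers of one family of finite type over $\C$.

\begin{cor}[Kodaira's list in rank $r$]\label{kodaira}
In each rank, each of the following classes is bounded, and its quivers have a bounded number of non-isolated vertices:
\begin{enumerate}
\item the non-parabolic $U$ whose Donaldson--Thomas transformation has finite order;
\item the $U$ with $u(a,a)>0$ for all nonzero $a\in\Ut$.
\end{enumerate}
\end{cor}

For $r=2$, the first class is the list of seven types above. The second consists of the cases $IV^*$, $III^*$, $II^*$, in which every line crosses itself. Our results are finiteness statements: we do not enumerate the families, and Remark~\ref{open} records two questions which we leave open.

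\subsection{Outline of the paper}

\textbf{Cluster varieties:} Section~\ref{cluster} defines $U$ and states what we need about theta functions. The main inputs are the theta basis of Gross, Hacking, Keel, and Kontsevich \cite{GHKK}, and the valuative independence and theta reciprocity theorems of Cheung, Magee, Mandel, and Muller \cite{CMMM}.

\textbf{The monodromy:} In Section~\ref{tropsec} we rewrite reciprocity as the identity $u(a,b)=u(\nu b,a)$ and study cusps. Stretch factors of mutation loops were introduced by Ishibashi and Kano \cite{IK1}, who treated $\tau$ for acyclic quivers in \cite{IK2}. The analogy with Nielsen--Thurston theory was developed in \cite{Is}. In that analogy, our cusps are reducing curves.

\textbf{Self-polar bodies:} Section~\ref{bodies} constructs a contractible space of convex bodies in $\Ut$, each of which is distorted only boundedly by $\nu$. A collar lemma shows that short lattice vectors are cusps. It follows that, unless $U$ is parabolic, some body has no short lattice vectors. For a symplectic vector space, self-polar bodies were studied by Berezovik and Karasev \cite{BK}. The use of an injective metric on a space of convex bodies follows Haettel \cite{Ha}.

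\textbf{Classification:} In Sections~\ref{compact} and~\ref{classification}, a body without short vectors is turned into a Fano compactification of $U$ with controlled singularities. This is an analogue of Mahler's compactness criterion, and it uses two theorems of Birkar \cite{Bi1,Bi2}. Besides \cite{Ma}, the closest earlier results also concern dimension $2$: the categorical classification of Caorsi and Cecotti \cite{CC}, and the theorem of Blanc and Cantat \cite{BC} bounding the degree of a loxodromic plane Cremona map, up to conjugacy, in terms of its dynamical degree.

\section{Cluster varieties and theta functions}\label{cluster}

\subsection{Defining $U$}

Let $Q$ be a quiver with $n$ vertices and with no loops, $2$-cycles, or frozen vertices. Let $N=\Z^n$ have basis $e_1,\dots,e_n$, and let $\omega(e_i,e_j)$ be the signed number of arrows from $i$ to $j$. Put $K=\ker\omega$ and $\Nb=N/K$. We assume that the rank $r$ of $\Nb$ is positive, and we use the same symbol for a vector in $N$ and its image in $\Nb$. Set
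\[
\Ut=\Nb\otimes\R,\qquad L=\{a\in\Ut : \omega(a,\Nb)\subset\Z\}\supset\Nb .
\]

Fix $c_1,\dots,c_n\in\C$ algebraically independent over $\Q$. Let $T=\Spec\C[\Nb]$ and $y_i=c_iz^{e_i}$. This identifies $T$ with a very general fiber of the initial $\X$-torus over $\Spec\C[K]$. For each $k$, let $T_k$ be the torus birational to $T$ whose regular functions are those which become Laurent polynomials under the substitution
\begin{equation}\label{mutation}
z^m\mapsto z^m(1+y_k)^{\omega(e_k,m)} .
\end{equation}
Define
\[
A=\C[T]\cap\C[T_1]\cap\dots\cap\C[T_n],\qquad U=\Spec A .
\]
By \cite[Theorem~3.9]{GHK} and flat base change, $A=\Gamma(\X,\mathcal{O})\otimes_{\Q[K]}\C$. Thus $U$ is the affine model of a very general fiber of $\X$. We will see in Section~\ref{compact} that $A$ is finitely generated.

Each $a\in\Ut$ gives a valuation on $\C(T)$, defined on Laurent polynomials by
\[
\val_a\Big(\sum f_mz^m\Big)=\min_{f_m\neq0}\omega(a,m).
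\]
Let $\Omega$ be the standard logarithmic volume form on $T$. It is regular and nowhere zero on each $T_k$. Every prime divisor over $T$ satisfies $\ord\Omega\geq-1$, with equality exactly for the valuations $\val_a$ with $a\in L$ primitive \cite[Section~1]{GHK}. We call the latter divisors \emph{toric}.

\subsection{Useful facts from \cite{GHKK} and \cite{CMMM}}

Since $Q$ has a reddening sequence, its cluster complex lies in no half-space. So the full Fock--Goncharov conjecture holds for $\X$, by \cite[Proposition~0.14]{GHKK}. For $b\in\Nb$, let $\vartheta_b$ and $\vartheta_b^-$ be the expansions of the corresponding theta function in the positive and negative chambers. Write $[x]_+=\max(x,0)$. We use the following facts.

\begin{enumerate}
\item[(T1)] \emph{Basis} \cite{GHKK}. The $\vartheta_b$ form a basis of $A$. We have $\vartheta_b=z^bF_b(y_1,\dots,y_n)$, where $F_b$ is a polynomial with non-negative integer coefficients and constant term $1$. If $\omega(e_k,b)<0$, then $y_k$ is a monomial of $F_b$. Products are finite sums
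\[
\vartheta_b\vartheta_{b'}=\vartheta_{b+b'}+\sum_{0\neq d\in\Z_{\geq0}^n}\alpha_d\,c^d\,\vartheta_{b+b'+d},\qquad \alpha_d\in\Z .
\]
\item[(T2)] \emph{Mutation invariance} \cite{GHKK}. Up to monomials in the $c_i$, the theta functions do not depend on the seed. Mutation at $k$ changes their labels by $b\mapsto b+[\omega(e_k,b)]_+e_k$. By \eqref{mutation}, the labels of the valuations $\val_a$ change by the same map.
\item[(T3)] \emph{Valuative independence} \cite[Theorem~1.1(1)]{CMMM}. For $a\in L$,
\[
\val_a\Big(\sum\gamma_b\vartheta_b\Big)=\min_{\gamma_b\neq0}\val_a(\vartheta_b).
\]
This asserts the linear independence of certain initial forms, so it passes from coefficients in $\Q(c)$ to coefficients in $\C$.
\item[(T4)] \emph{Reciprocity} \cite[Theorem~1.1(2)]{CMMM}. For $a,b\in\Nb$, we have $\val_a(\vartheta_b)=\val_{-b}(\vartheta_a^-)$.
\end{enumerate}

To match (T4) with \cite{CMMM}, note that the chiral dual of our seed is obtained by replacing $\omega$ with $-\omega$. This replaces the scattering diagram and its broken lines with their images under $-1$, and leaves the attached monomials unchanged. So $\vartheta^-_a$ is the chiral dual theta function with label $a$.

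\subsection{The Donaldson--Thomas transformation}

Let $\mathfrak{p}$ be the path-ordered product from the negative to the positive chamber, so that $\mathfrak{p}(\vartheta_b^-)=\vartheta_b$. Along a reddening sequence, $\mathfrak{p}$ is a finite composition of maps
\begin{equation}\label{wall}
z^m\mapsto z^m(1+c^dz^d)^{\pm\omega(d,m)},\qquad d\in N .
\end{equation}
Let $\iota$ invert all the $z^m$ and $c_i$, and let $\tau=\iota\circ\mathfrak{p}^{-1}$, an automorphism of the field $\Q(c)(T)$. Up to inversion, this is the Donaldson--Thomas transformation of \cite{GS}. It is a composition of mutations and a seed isomorphism, so it permutes the functions $c^d\vartheta_b$. Its square fixes the $c_i$, and therefore defines an automorphism $\tau^2$ of $U$.

\begin{dfn}
The \emph{monodromy} $\nu\colon\Ut\to\Ut$ is defined by $\val_{\nu a}=\val_a\circ\,\tau$. For any Euclidean norm $|\cdot|$, its \emph{stretch factor} is
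\[
\lambda=\lim_{k\to\infty}\Big(\max_{|a|=1}\max\big(|\nu^ka|,|\nu^{-k}a|\big)\Big)^{1/k}.
\]
\end{dfn}

The map \eqref{wall} acts on valuations by $a\mapsto a\pm[\pm\omega(d,a)]_+d$, and $\iota$ acts by $-1$. Hence $\nu$ is a piecewise linear homeomorphism which preserves $L$ and $\Nb$, and
\begin{equation}\label{modN}
a+\nu a\in\Nb\qquad\text{for all }a\in L .
\end{equation}

\section{$\Ut$ and its monodromy}\label{tropsec}

\subsection{The theta pairing}

For $a\in\Ut$ and $b\in\Nb$, let $u(a,b)=-\val_a(\vartheta_b)$ be the order of the pole of $\vartheta_b$ at $a$. It is an integer when $a\in L$. By (T1),
\begin{equation}\label{uformula}
u(a,b)=\omega(b,a)+\max\{\omega(d,a) : y^d\text{ is a monomial of }F_b\}.
\end{equation}
We call a function \emph{sublinear} if it is convex and positively homogeneous.

\begin{lem}\label{pairing}
The pairing $u$ extends continuously to $\Ut\times\Ut$. In the coordinates of any seed it is sublinear in each argument, and it is rational piecewise linear in one argument when the other is rational. Moreover,
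\begin{gather}
u(a,b)\geq\omega(b,a),\qquad u(a,b)+u(b,a)\geq0,\label{positive}\\
u(a,b)=u(\nu b,a)=u(\nu a,\nu b).\label{recip}
\end{gather}
Finally, $\tau^{-1}\vartheta_b$ equals $\vartheta_{\nu b}$ up to a monomial in the $c_i$.
\end{lem}

\begin{proof}
For $a,b\in\Nb$, (T4) gives
\[
\val_a(\vartheta_b)=\val_{-b}(\mathfrak{p}^{-1}\vartheta_a)=\val_b(\tau\vartheta_a)=\val_{\nu b}(\vartheta_a).
\]
The second expression shows that $u(a,\cdot)$ is a maximum of finitely many integral linear functions. The same holds for $u(\cdot,b)$ by \eqref{uformula}. So $u$ extends by homogeneity to rational points, and by separate convexity to real points. By (T2), this applies in every seed. The display proves the first equality in \eqref{recip}, and applying that equality twice gives the second. The inequalities \eqref{positive} follow from \eqref{uformula}.

If $\tau^{-1}\vartheta_b=c^d\vartheta_{b'}$, then $u(a,b')=u(\nu^{-1}a,b)=u(a,\nu b)$ for all $a$. So for general $a\in L$, the initial forms of $\vartheta_{b'}$ and $\vartheta_{\nu b}$ are proportional monomials. By (T3), $b'=\nu b$.
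\end{proof}

\begin{lem}\label{balanced}
Let $a\in L$, and let $f_1,\dots,f_s\in A$ satisfy $\val_a(f_i)\geq0$ and $\val_{\nu a}(f_i)\geq0$. Then $\val_a(f)=0$ for every nonzero $f\in\C(T)$ which is algebraic over $\C(f_1,\dots,f_s)$.
\end{lem}

\begin{proof}
Let $0\neq f\in A$, and let $\vartheta_b$ appear in its expansion. By (T3) and Lemma~\ref{pairing},
\[
\val_a(f)+\val_{\nu a}(f)\leq-u(a,b)-u(\nu a,b)=-u(a,b)-u(b,a)\leq0 .
\]
If $f\in\C[f_1,\dots,f_s]$, then both terms on the left are non-negative, so both vanish. Thus $\val_a$ is trivial on $\C(f_1,\dots,f_s)$, and hence on its algebraic extensions.
\end{proof}

\begin{lem}\label{window}
Let $a\in L$ and $b\in\Nb$. If $u(a,\nu^ib)\leq0$ for $-1\leq i\leq r-1$, then $u(a,\nu^ib)=0$ for all $i\in\Z$.
\end{lem}

\begin{proof}
We may assume $b\neq0$. Put $b_i=\nu^ib$, and let $\mathcal{F}_j$ be the algebraic closure of $\Q(c)(\vartheta_{b_0},\dots,\vartheta_{b_j})$ in $\Q(c)(T)$. The transcendence degrees of $\mathcal{F}_0\subset\dots\subset\mathcal{F}_r$ over $\Q(c)$ lie between $1$ and $r$. So $\mathcal{F}_j=\mathcal{F}_{j+1}$ for some $j\leq r-1$. Then $\tau^{-1}\mathcal{F}_j\subset\mathcal{F}_j$. Equality holds, because both fields are relatively algebraically closed and have the same transcendence degree. Hence every $\vartheta_{b_i}$ lies in $\mathcal{F}_j$.

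Since $u(\nu a,b_i)=u(a,b_{i-1})$, both $\val_a$ and $\val_{\nu a}$ are non-negative on $\vartheta_{b_0},\dots,\vartheta_{b_{r-1}}$. Now apply Lemma~\ref{balanced}.
\end{proof}

\subsection{Cusps}

\begin{dfn}\label{cuspdef}
Points $a,b\in\Ut$ are \emph{orthogonal} if $u(a,\nu^ib)=0$ for all $i\in\Z$. This relation is symmetric by \eqref{recip}. A \emph{cusp} is a nonzero rational point which is orthogonal to itself. The vertices of the \emph{cusp complex} are the cusps which are primitive in $\Nb$, and its simplices are the finite sets of pairwise orthogonal vertices. We call $U$ \emph{parabolic} if the cusp complex is nonempty and contractible.
\end{dfn}

The next proposition is not needed for Theorem~\ref{main}. It shows that the existence of a cusp is a restrictive condition.

\begin{prop}\label{criterion}
There is a cusp if and only if $\nu$ fixes a nonzero rational point $a$ with $u(a,a)=0$. In that case, $\tau^2$ preserves a subfield of $\C(U)$ whose transcendence degree is strictly between $0$ and $r$.
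\end{prop}

\begin{proof}
Such a fixed point is a cusp. Conversely, let $b\in\Nb$ be a cusp, and put $b_i=\nu^ib$. The field generated by the $\vartheta_{b_i}$ is $\tau^2$-invariant and is larger than $\C$. By Lemma~\ref{balanced}, $\val_b$ is trivial on it, so its transcendence degree is less than $r$.

Let $C=\{x : u(x,b_i)\leq0\text{ for }-1\leq i\leq r-1\}$, a rational polyhedral cone. By Lemma~\ref{window}, $C$ is the set of points orthogonal to $b$. So it is $\nu$-invariant and contains each $b_i$. Let
\[
F=\{x' : u(x,x')\leq0\text{ for all }x\in C\}.
\]
This is a $\nu$-invariant rational polyhedral cone containing $b$. For $x'\in F$ we have $u(x',b_i)=u(b_{i+1},x')\leq0$. So $F\subset C$, and by \eqref{positive}, $u$ vanishes on $F\times F$.

If $\omega(e_k,x)>0>\omega(e_k,x')$, then $u(x,x')+u(x',x)>0$ by (T1) and \eqref{uformula}. Hence no $\omega(e_k,\cdot)$ changes sign on $F$. So $F$ is strictly convex, and each mutation is linear on $F$. Repeating this in successive seeds, we see that $\nu$ is linear on $F$. It therefore permutes the primitive generators of the edges of $F$, and we take $a$ to be their sum.
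\end{proof}

\begin{eg}\label{ranktwo}
Let $r=2$. Then $\nu$ is one of the half-turns $\nu_\pm$ of \cite[Section~3.7]{Ma}, and $u$ is described in terms of straight lines in \cite{Ma2}. Table~\ref{tab} lists the cases. The parabolic varieties are those in the last row, where $\mu$ is a parabolic matrix.

The type $I_k^*$ comes from the quiver of the canonical algebra with $k+4$ weights equal to $2$, which has a reddening sequence by \cite{FuG}. So the parabolic cases cannot all be included in Theorem~\ref{main}. This example is not used in the proofs.
\end{eg}

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Case in \cite{Ma} & $\nu$ & $\lambda$ & Cusp complex\\ \hline
$II$, $III$, $IV$, $IV^*$, $III^*$, $II^*$ & finite order & $1$ & empty\\ \hline
$I_0^*$ & identity & $1$ & infinite and discrete\\ \hline
$\Tr\mu<-2$ & hyperbolic & spectral radius of $\mu$ & empty\\ \hline
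$\Tr\mu=-2$, $\mu\neq-\mathrm{Id}$ & shear & $1$ & one point\\ \hline
\end{tabular}
\medskip
\caption{The rank $2$ cases.}\label{tab}
\end{table}

\section{Self-polar bodies in $\Ut$}\label{bodies}

\subsection{A symmetric pairing}

Fix a real number $q>\lambda$. Put $\kappa(k)=\max(k,-k-1)$, and define
\[
[a,b]=\sup_{k\in\Z}\,q^{-\kappa(k)}\,u(a,\nu^kb).
\]
Since $q>\lambda$, there is a constant $C_0$ with $[a,b]\leq C_0|a||b|$. By \eqref{recip}, $u(a,\nu^kb)=u(b,\nu^{-k-1}a)$, so $[\cdot,\cdot]$ is symmetric. The terms with $k=0$ and $k=-1$ are $u(a,b)$ and $u(b,a)$, and $|\kappa(k+1)-\kappa(k)|\leq1$. Therefore
\begin{equation}\label{bracket}
[a,b]\geq|\omega(a,b)|,\qquad [\nu^{\pm1}a,b]\leq q\,[a,b].
\end{equation}
For subsets $B,B'\subset\Ut$, write $[B,B']$ for the supremum of $[\cdot,\cdot]$ on $B\times B'$. Let $B^\circ=\{a:[a,B]\leq1\}$.

\begin{dfn}
A \emph{self-polar body} is a compact neighborhood $P$ of $0$ with $P=P^\circ$. Let $\TT_q$ be the set of these. For $P\in\TT_q$, put
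\[
\|a\|=\|a\|_P=[a,P],\qquad \sys(P)=\min\{\|b\| : 0\neq b\in\Nb\}>0 .
\]
\end{dfn}

The function $\|\cdot\|$ is sublinear in the coordinates of every seed, and $P$ is its unit ball. We have
\begin{equation}\label{norm}
[a,b]\leq\|a\|\,\|b\|,\qquad \|\nu^{\pm1}a\|\leq q\,\|a\| .
\end{equation}

\begin{lem}\label{completion}
Every neighborhood $B$ of $0$ with $[B,B]\leq1$ is contained in a self-polar body.
\end{lem}

\begin{proof}
By Zorn's lemma, there is a maximal set $P\supset B$ with $[P,P]\leq1$. Clearly $P\subset P^\circ$. Let $a\in P^\circ$ and $s=[a,a]$. If $s\leq1$, then $a\in P$ by maximality. If $s>1$, then $a/\sqrt s\in P$ for the same reason. This gives $\sqrt s=[a,a/\sqrt s]\leq1$, a contradiction. So $P=P^\circ$. This set is closed, and it is bounded by \eqref{bracket}, since it lies in $B^\circ$.
\end{proof}

For $P,P'\in\TT_q$, the number $[P,P']$ is the least $t$ with $P\subset tP'$. By symmetry, it is also the least $t$ with $P'\subset tP$. So $d(P,P')=\log[P,P']$ is a metric on $\TT_q$.

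\begin{lem}\label{hyperconvex}
Let $\sigma$ be a finite, possibly empty, set of pairwise orthogonal cusps, and let $\eta>0$. Then
\[
\mathcal{H}(\sigma,\eta)=\{P\in\TT_q : \|v\|_P\leq\eta\text{ for all }v\in\sigma\}
\]
is nonempty and contractible. In particular, $\TT_q$ is contractible.
\end{lem}

\begin{proof}
The condition on $P$ says that $\eta^{-1}\sigma\subset P$. Since $[\sigma,\sigma]=0$, Lemma~\ref{completion} applies to the union of $\eta^{-1}\sigma$ with a small ball. So $\mathcal{H}(\sigma,\eta)$ is nonempty.

Let $P_i\in\mathcal{H}(\sigma,\eta)$ and $\rho_i\geq0$ be any nonempty family with $d(P_i,P_j)\leq\rho_i+\rho_j$ for all $i,j$. The set
\[
B=\eta^{-1}\sigma\cup\bigcup_ie^{-\rho_i}P_i
\]
satisfies $[B,B]\leq1$. A self-polar body $P\supset B$ lies in $\mathcal{H}(\sigma,\eta)$ and has $d(P,P_i)\leq\rho_i$ for all $i$. Thus $\mathcal{H}(\sigma,\eta)$ is a hyperconvex metric space. By \cite{AP}, it is a retract of any Banach space in which it is isometrically embedded, and so it is contractible.
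\end{proof}

\subsection{The thick-thin decomposition}

\begin{lem}[collar lemma]\label{collar}
If $a,b\in\Nb$ and $\|a\|\,\|b\|<q^{-r}$, then $a$ and $b$ are orthogonal.
\end{lem}

\begin{proof}
For $-1\leq i\leq r-1$, the integer $u(a,\nu^ib)$ is at most $q^{\kappa(i)}[a,b]<1$. Now apply Lemma~\ref{window}.
\end{proof}

\begin{prop}\label{thick}
If $U$ is not parabolic, then some $P\in\TT_q$ has $\sys(P)\geq q^{-r/2}$.
\end{prop}

\begin{proof}
Put $\delta=q^{-r/2}$, and suppose that $\sys(P)<\delta$ for all $P$. For each vertex $v$ of the cusp complex, let $\mathcal{V}_v=\{P:\|v\|_P<\delta\}$. These open sets cover $\TT_q$, by Lemma~\ref{collar} with $a=b$. The cover is locally finite, since bounded subsets of $\Ut$ contain finitely many lattice points.

If $\bigcap_{v\in\sigma}\mathcal{V}_v$ is nonempty, then $\sigma$ is a simplex by Lemma~\ref{collar}. Conversely, if $\sigma$ is a simplex, then this intersection is the increasing union of the sets $\mathcal{H}(\sigma,\eta)$ for $\eta<\delta$. Each compact subset lies in one of these. So by Lemma~\ref{hyperconvex}, the intersection is nonempty and weakly contractible.

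Thus the nerve of the cover is the cusp complex, and by the nerve theorem \cite{Mc} it is weakly equivalent to $\TT_q$. So the cusp complex is contractible, and $U$ is parabolic.
\end{proof}

The index of $\Nb$ in $L$ is not bounded a priori. Nevertheless, $\sys(P)$ controls the short vectors of $L$.

\begin{lem}\label{lattices}
Every nonzero $a\in L$ satisfies $\|a\|\geq\sys(P)/(1+q)$.
\end{lem}

\begin{proof}
By \eqref{norm}, it is enough to find a nonzero $b\in\Nb$ with $\|b\|\leq\|a\|+\|\nu a\|$. By \eqref{modN}, we can take $b=a+\nu a$, unless $\nu a=-a$. In that case, choose $k$ with $\omega(e_k,a)\neq0$. In the coordinates of the seed obtained by mutating at $k$, the sum of the points $a$ and $-a$ is $b=|\omega(e_k,a)|\,e_k$. This is a nonzero point of $\Nb$, and $\|\cdot\|$ is sublinear in these coordinates too.
\end{proof}

\section{Compactifications of $U$}\label{compact}

\subsection{Polytopes}

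The following construction is that of \cite[Section~8]{GHKK}, cf.\ also \cite{CMMM}. We give a proof because we need to keep track of the boundary.

Let $S\subset L$ be a finite set of primitive vectors, with positive integer weights $n_s$. Suppose that the rational convex polyhedron
\[
\Pi=\{b\in\Ut : u(s,b)\leq n_s\text{ for all }s\in S\}
\]
is bounded. For $m\geq0$, let $R_m=\{f\in A:\val_s(f)\geq-mn_s\text{ for all }s\in S\}$. By (T3), the $\vartheta_b$ with $b\in m\Pi\cap\Nb$ form a basis of $R_m$.

\begin{prop}\label{proj}
The variety $Y=\Proj\bigoplus_mR_m$ is a normal projective compactification of $U$. The components $D_s$ of its reduced boundary $D$ correspond to valuations $\val_s$ with $s\in S$, and $\operatorname{div}\Omega=-D$. The divisor $H=\sum n_sD_s$ is $\Q$-Cartier and ample, $H^0(Y,mH)=R_m$, and
\begin{equation}\label{support}
\val_a(H)=\max_{b\in\Pi}u(a,b)\qquad\text{for }a\in L .
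\end{equation}
\end{prop}

\begin{proof}
Write $\mathbf{R}=\bigoplus R_mt^m\subset A[t]$. Choose finitely many generators of the semigroup of lattice points in the cone over $\Pi$. Express each lattice point of $m\Pi$ as a sum of generators, and form the corresponding product of theta functions. By (T1), the matrix of these products in the theta basis of $R_m$ has entries in $\Z[c]$, and it is the identity at $c=0$. Since the $c_i$ are algebraically independent, this matrix is invertible. So $\mathbf{R}$ is finitely generated. As $A=\bigcup R_m$, the open subset $t\neq0$ of $Y$ is $U$.

The ring $\mathbf{R}$ is the intersection of $\C[T][t]$, the $\C[T_k][t]$, and the rings of the discrete valuations
\[
\sum f_mt^m\mapsto\min_m\big(\val_s(f_m)+mn_s\big),\qquad s\in S .
\]
So it is a Krull domain, and the valuations of its height one primes occur in this defining family. It follows that $Y$ is normal, that each prime divisor of $U$ is a divisor of $T$ or of some $T_k$, and that each boundary component is given by some $\val_s$. Hence $\operatorname{div}\Omega=-D$ and $H^0(Y,mH)=R_m$.

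For sufficiently divisible $m$, the sheaf $\mathcal{O}_Y(m)$ is very ample, and its section $t^m$ has divisor $mH$. Then $\val_a(mH)$ is the maximum of $-\val_a$ on $R_m\setminus\{0\}$. By (T3), this gives \eqref{support}.
\end{proof}

In particular, $K_Y+D\sim0$, and the log discrepancy of a prime divisor over $(Y,D)$ is $1+\ord\Omega$. It is $0$ for toric divisors and at least $1$ for all others.

\subsection{A transference theorem}

Recall that a variety is \emph{$\epsilon$-lc} if its canonical class is $\Q$-Cartier and all log discrepancies are at least $\epsilon$. We use the following two theorems of Birkar.

\begin{enumerate}
\item[(B1)] \cite[Theorem~1.1]{Bi1} For fixed $r$ and $\epsilon>0$, the $\epsilon$-lc Fano varieties of dimension $r$ form a bounded family.
\item[(B2)] \cite[Theorem~1.1 and the extension stated after it]{Bi2} There is a positive integer $m_r$ with the following property. Let $Z$ be a terminal projective variety of dimension $r$. Let $M$ be an effective nef and big $\Q$-divisor whose nonzero coefficients are at least $1$, and suppose that $M-K_Z$ is pseudo-effective. Then $|m_rM|$ defines a birational map.
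\end{enumerate}

Fix $P\in\TT_q$, and put $\widetilde P=\bigcup_kq^{-\kappa(k)}\nu^k(P)$, so that
\begin{equation}\label{Ptilde}
\|a\|=\sup_{b\in\widetilde P}u(a,b).
\end{equation}
The next result says that if there are no short valuations, then there are many short theta functions.

\begin{prop}\label{transference}
Suppose that $\|a\|\geq\epsilon>0$ for all nonzero $a\in L$. Then the functions $\vartheta_b$ with $\|b\|\leq3m_rq/\epsilon$ generate the field $\C(T)$.
\end{prop}

\begin{proof}
For primitive $s\in L$, let $n_s=\lceil\|s\|/\epsilon\rceil$. Thus $\|s\|/\epsilon\leq n_s\leq2\|s\|/\epsilon$.

Suppose $\|b\|=3q/\epsilon$. Since $\|b\|=[P,b]$, there are $p\in P$ and $k\in\Z$ with $u(p,\nu^kb)>2q^{\kappa(k)+1}/\epsilon$. The point $a=\nu^{-k}p$ satisfies $\|a\|\leq q^{|k|}\leq q^{\kappa(k)+1}$, and so $u(a,b)>2\|a\|/\epsilon$. By continuity and homogeneity, there is a primitive $s\in L$ with $u(s,b)>n_s$.

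By compactness, we can choose a finite set $S$ such that the corresponding polyhedron $\Pi$ misses the sphere $\|b\|=3q/\epsilon$. Since $\Pi$ is convex and contains $0$, we get
\begin{equation}\label{Pi}
\Pi\subset\{b:\|b\|<3q/\epsilon\}.
\end{equation}
Let $Y$, $D$, $H$ be as in Proposition~\ref{proj}. By \eqref{Ptilde}, $\Pi$ contains $\epsilon^{-1}\widetilde P$. So \eqref{support} gives
\begin{equation}\label{atleastone}
\val_a(H)\geq\|a\|/\epsilon\geq1\qquad\text{for all nonzero }a\in L .
\end{equation}

For small rational $\eta>0$, the pair $(Y,D-\eta H)$ is klt. Let $\pi\colon Z\to Y$ be a $\Q$-factorial terminal model of this pair, which extracts exactly the exceptional divisors of log discrepancy at most $1$ \cite[Corollary~1.4.3]{BCHM}. The log discrepancy of a divisor $E$ is $1+\ord_E\Omega+\eta\ord_EH$. So each prime divisor on $Z$ is either toric, or satisfies $\ord_E\Omega=\ord_EH=0$. Hence $-K_Z=-\operatorname{div}\Omega$ is effective. By \eqref{atleastone}, the nonzero coefficients of $M=\pi^*H$ are at least $1$.

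By (B2), the space $H^0(Z,\lfloor m_rM\rfloor)=R_{m_r}$ defines a birational map. It contains $1$, so it generates $\C(T)$. The claim now follows from \eqref{Pi}.
\end{proof}

\section{Classification}\label{classification}

\subsection{A compactness criterion}

For $P\in\TT_q$ and $t>0$, let $S_t$ be the finite set of primitive $a\in L$ with $\|a\|\leq t$. Give each of these weight $1$, and let $\Pi_t$ be the corresponding polyhedron. When $\Pi_t$ is bounded, let $(Y_t,D_t)$ be the compactification from Proposition~\ref{proj}.

\begin{thm}[the thick cases]\label{mahler}
Fix $r$, $q_0>1$, and $\delta>0$. Consider all quivers of rank $r$ with a reddening sequence, together with a number $q$ and a body $P$ such that
\[
\lambda<q\leq q_0,\qquad P\in\TT_q,\qquad\sys(P)\geq\delta .
\]
Put $\epsilon=\delta/(1+q_0)$ and $t_0=3m_rq_0^2/\epsilon$.
\begin{enumerate}
\item For each fixed $t\geq t_0$, the polyhedron $\Pi_t$ is bounded, the pairs $(Y_t,D_t)$ form a bounded family, and $|S_t|$ is bounded.
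\item The pairs $(U,\tau^2)$ form a bounded family.
\item The number of non-isolated vertices is bounded.
\item The maps $\nu^2$ fall into finitely many piecewise linear conjugacy classes.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma~\ref{lattices}, $\|a\|\geq\epsilon$ for all nonzero $a\in L$.

(1) Suppose that $\Pi_t$ is unbounded. Its recession cone contains a nonzero $a\in\Nb$, so $u(s,a)\leq0$ for all $s\in S_t$. Let $0\neq b\in\Nb$ satisfy $\|b\|\leq3m_rq/\epsilon$. By \eqref{norm}, both $b$ and $\nu b$ are positive multiples of elements of $S_t$. Therefore
\[
u(a,b)=u(\nu b,a)\leq0,\qquad u(\nu a,b)=u(b,a)\leq0 .
\]
By Proposition~\ref{transference} and Lemma~\ref{balanced}, $\val_a$ is trivial on $\C(T)$. This contradicts $a\neq0$.

Since all the weights are $1$, we have $H=D_t\sim-K_{Y_t}$, so $-K_{Y_t}$ is ample. With respect to $Y_t$, a divisor $E$ has log discrepancy $1+\ord_E\Omega+\ord_ED_t$. This is at least $1$ unless $E$ is toric. By \eqref{Ptilde}, $\Pi_t$ contains $t^{-1}\widetilde P$. So by \eqref{support}, the toric divisor $\val_a$ has log discrepancy
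\begin{equation}\label{discrepancy}
\val_a(D_t)\geq\|a\|/t\geq\epsilon/t .
\end{equation}
By (B1), the $Y_t$ form a bounded family. Since $D_t$ is anticanonical, so do the pairs $(Y_t,D_t)$.

We may therefore choose log resolutions of these pairs in a bounded family. On such a resolution, each $\val_a$ with $0\neq a\in L$ is a monomial valuation, with integer weights, at a stratum of the polar divisor of $\Omega$. Each component of the polar divisor satisfies \eqref{discrepancy}. For $s\in S_t$ we have $\val_s(D_t)\leq1$ by \eqref{support}, so the weights of $\val_s$ add up to at most $t/\epsilon$. The number of strata is bounded, and hence so is $|S_t|$.

(2) Let $(Y,D)$ and $(Y',D')$ be the pairs for $t=t_0$ and $t=q_0^2t_0$. By (1), there is a uniform $\ell$ such that $\ell D$ and $\ell D'$ are very ample. Let $1,f_1,\dots,f_p$ be a basis of $H^0(Y',\ell D')$. Then $p$ is bounded, and $f=(f_1,\dots,f_p)$ is a closed embedding of $U$ in $\mathbb{A}^p$.

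For $s\in S_{t_0}$, both $s$ and $\nu^2s$ lie in $S_{q_0^2t_0}$. Since $\val_s(\tau^2f_i)=\val_{\nu^2s}(f_i)$, all the $f_i$ and $\tau^2f_i$ lie in $H^0(Y,\ell D)$. So the graph of $\tau^2$, which is the image of $(f,\tau^2f)\colon U\to\mathbb{A}^{2p}$, has degree at most $(\ell D)^r$. Subvarieties of bounded degree form a bounded family, which proves (2).

Note that $\tau^2$ is determined by two tuples of sections of $\ell D$. So the triples $(Y,D,\tau^2)$, with $\tau^2$ viewed as a birational self-map of $Y$, also form a bounded family.

(3) Take a resolution of $Y$ in a bounded family, and let $\widetilde U$ be the preimage of $U$. Since $Y$ is rational, $\Pic(\widetilde U)$ has bounded rank. By \eqref{discrepancy}, no toric divisor has a center on $U$, so $\Omega$ is regular on $\widetilde U$. Hence $\Omega$ vanishes along every exceptional divisor over $\widetilde U$. On the other hand, a prime divisor of $T$ or $T_k$ has a center on $U$ and satisfies $\ord\Omega=0$. It is therefore a divisor on $\widetilde U$.

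Suppose there are $n'$ non-isolated vertices. For each such vertex $k$, choose a component $E_k$ of $\{1+y_k=0\}\subset T_k$. By \eqref{mutation}, $\ord_{E_k}(z^m)=\omega(e_k,m)$, so $E_k$ is not a divisor of $T$. If $E_j=E_k$, then $e_j=e_k$ in $\Nb$, and both $1+y_j$ and $1+y_k$ vanish on $E_k$. This forces $c_j=c_k$, so $j=k$.

A rational function whose divisor on $\widetilde U$ is supported on the $E_k$ is a unit on $T$, hence a monomial. So the classes of the $E_k$ span a subgroup of $\Pic(\widetilde U)$ of rank at least $n'-r$. This bounds $n'$.

(4) Let $Y_1\to Y$ be a log resolution. Choose a smooth projective $Y_2$ with birational morphisms $p_1,p_2\colon Y_2\to Y_1$ resolving $\tau^2$, such that the exceptional loci and the preimages of the boundary form a simple normal crossing divisor. The cone complex $\Sigma_i$ of the polar divisor of $\Omega$ on $Y_i$ is piecewise linearly identified with $\Ut$. The morphisms $p_1,p_2$ induce homeomorphisms $\Sigma_2\to\Sigma_1$, and $\nu^2$ is one of these composed with the inverse of the other.

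These homeomorphisms are determined by finite combinatorial data: the strata, their incidences and images, and the multiplicities in the pullbacks of the boundary components. The triples $(Y,D,\tau^2)$ are bounded. So after stratifying the base into finitely many pieces and passing to finite covers, we can choose $Y_1$ and $Y_2$ in families in which these data are constant. This proves (4).
\end{proof}

\subsection{The non-parabolic cases}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $q=q_0=2\Lambda$ and $\delta=q_0^{-r/2}$. By Proposition~\ref{thick}, Theorem~\ref{mahler} applies. This gives (1), (2), and (3), since $\lambda$ depends only on the piecewise linear conjugacy class of $\nu^2$.

For (4), suppose $\lambda=1$, and take $q_0=2$ and $\delta=2^{-r/2}$. By Proposition~\ref{thick}, Theorem~\ref{mahler} applies for every $q\in(1,2]$. So there is a bound $|S_{2t_0}|\leq\beta$, with $\beta$ an integer independent of $q$. Put $j=\beta^\beta$, and choose $q>1$ with $q^{2j}\leq2$.

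By \eqref{norm}, each of the $j+1$ maps $\nu^{2i}$ with $0\leq i\leq j$ sends $S_{t_0}$ into $S_{2t_0}$. Two of them must agree on $S_{t_0}$. So for some $i>0$, the map $\nu^{2i}$ fixes $S_{t_0}$ pointwise. Then $\tau^{2i}$ preserves each $R_m$, and extends to an element of $\Aut(Y_{t_0},D_{t_0})$. This is a linear algebraic group, since $D_{t_0}$ is ample. Its identity component preserves every boundary stratum of an equivariant log resolution, and so it fixes every toric valuation. Hence $\nu$ has finite order. The order is bounded by (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{kodaira}]
In the first class, $\lambda=1$. In the second class there are no cusps. Moreover, $u(a,a)$ is $\nu$-invariant by \eqref{recip}, and it is bounded above and below by positive multiples of $|a|^2$. So $\lambda=1$ again. Now apply Theorem~\ref{main} with $\Lambda=1$.
\end{proof}

\subsection{The parabolic cases}

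Mandel showed that $\Ut$ determines the charge of a log Calabi--Yau surface, although it need not determine the deformation type \cite[Section~3.9]{Ma}. The following counterpart holds in every rank, whether or not $U$ is parabolic.

\begin{cor}
The varieties $U$ with given tropical data $(\Ut,\Nb,u,\nu)$ form a bounded family, and their quivers have a bounded number of non-isolated vertices.
\end{cor}

\begin{proof}
These data determine $r$, $\lambda$, the set $\TT_{2\lambda}$, and the function $\sys$ on it. Choose any $P\in\TT_{2\lambda}$, and apply Theorem~\ref{mahler} with $q=q_0=2\lambda$ and $\delta=\sys(P)$.
\end{proof}

\begin{rmk}\label{open}
We leave two questions open. First, can a variety $U$ with finite order monodromy be parabolic? This does not happen for $r=2$. If it never happens, then the word ``non-parabolic'' can be removed from Corollary~\ref{kodaira}. Second, like \cite{Ma}, we have worked with the varieties $U$ up to deformation. Do the quivers in Theorem~\ref{main} which have no isolated vertices lie in finitely many mutation classes? To answer this, one would need to control the different cluster structures carried by the members of a bounded family.
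\end{rmk}

\end{document}
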